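\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\E}{\mathbf E}
\newcommand{\bS}{\mathbf S}
\newcommand{\bN}{\mathbf N}
\newcommand{\M}{\mathbf M}
\newcommand{\Av}{\mathsf A}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\dist}{\operatorname{dist}}
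\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Exp}{\operatorname{Exp}}

\begin{document}

\title{Free Boundary Minimal Submanifolds in Arbitrary Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Almgren's constrained free boundary problem asks for a smooth minimal submanifold of given dimension $k$ which stays inside a compact Riemannian manifold $M^N$ and meets $\partial M$ orthogonally. We solve it in the class of proper immersions for all $3\le k\le N-1$, with no hypothesis on $M$ or $\partial M$. The solutions are connected, have no singularities, have non-empty boundary, and do not touch $\partial M$ at interior points. There are infinitely many of them; a sequence equidistributes in $M$, and its boundaries equidistribute in $\partial M$. When $2k<N$ we obtain properly embedded solutions for an open and dense set of metrics.
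\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem and main results}

A minimal submanifold of a Riemannian manifold $M$ has \emph{free boundary} if its boundary lies on $\partial M$ and it meets $\partial M$ at right angles there. The existence theory for such submanifolds goes back to Courant \cite{Courant}. In the 1960s Almgren \cite{Almgren} developed a Morse theory for area in every dimension and codimension, and it left open the following problem (see \cite[Question 2]{LZ}).

\begin{question}\label{Q}
Let $(M^N,g)$ be a compact Riemannian manifold with non-empty boundary, and let $k<N$. Does $M$ contain a smooth embedded $k$-dimensional minimal submanifold with free boundary?
\end{question}

The requirement that the solution stay in $M$ is serious. For $k=1$ it cannot always be met \cite{Bos}. For $k=2$, mapping methods \cite{Struwe,Fraser,Pigati} produce branched immersions, which may cross $\partial M$ unless some convexity is assumed.

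Most of what is known concerns hypersurfaces. After work of Gr\"uter--Jost \cite{GJ} and De Lellis--Ramic \cite{DR} on convex boundaries, Li and Zhou \cite{LZ} answered Question \ref{Q} for $k=N-1$ and $3\le N\le 7$. Their hypersurface may have empty boundary, and it may touch $\partial M$ at interior points. They conjectured that touching really occurs, and they did not expect a properly embedded solution in every Euclidean domain. Wang \cite{Wang1} found infinitely many solutions of the same kind. Properness \cite{SWZ} and non-empty boundary \cite{Wang2} have been obtained for generic metrics. Bellettini, Li, Parise and Sarnataro \cite{BLPS} recently extended min-max existence to all $N$, allowing a singular set.

In higher codimension min-max gives a varifold. Zhang and Zhu \cite{ZZ} proved that such varifolds are integral and described their mass on $\partial M$. To our knowledge, for $3\le k\le N-2$ no smooth solution, immersed or embedded, was known even in a general convex domain of $\R^N$.

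We call an immersion $f:\Si\to M$ of a compact manifold \emph{proper} if $f^{-1}(\partial M)=\partial\Si$. Let $\Gr_k(M)$ be the bundle of unoriented tangent $k$-planes with its natural measure, and let $|\cdot|$ denote volume.

\begin{theorem}\label{T:main}
Let $(M^N,g)$ be a smooth compact connected Riemannian manifold with $\partial M\neq\emptyset$, and let $3\le k\le N-1$. There are compact connected $k$-manifolds $\Si_j$ with $\partial\Si_j\ne\emptyset$, and immersions of them into $M$, such that
\begin{itemize}
\item[(i)] each immersion is proper and smooth up to the boundary;
\item[(ii)] $\Si_j$ is minimal and meets $\partial M$ orthogonally;
\item[(iii)] for all continuous $\Phi:\Gr_k(M)\to\R$ and $\phi:\partial M\to\R$,
\[
\frac1{|\Si_j|}\int_{\Si_j}\Phi(T_x\Si_j)\to\frac1{|\Gr_k(M)|}\int_{\Gr_k(M)}\Phi,
\qquad
\frac1{|\partial\Si_j|}\int_{\partial\Si_j}\phi\to\frac1{|\partial M|}\int_{\partial M}\phi .
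\]
\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(a)] By (iii) there are infinitely many geometrically distinct solutions. The theorem applies to every smooth compact domain of $\R^N$.
\item[(b)] For hypersurfaces it gives smoothness in all dimensions, properness and non-empty boundary for every metric. The price is self-intersection.
\item[(c)] We do not prove embeddedness for every metric. We also do not treat $k=2$, since the proof uses that the catenoid has planar ends.
\end{itemize}
\end{remark}

Below the middle dimension, self-intersections can be removed by perturbing the metric. This answers Question \ref{Q} as stated for generic metrics.

\begin{corollary}\label{C:emb}
Let $3\le k<N/2$. For an open and dense set of smooth metrics, $M$ contains a smooth, compact, properly embedded $k$-dimensional free boundary minimal submanifold with non-empty boundary.
\end{corollary}

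\subsection{Main ideas of the proof}

We do not use min-max. We start with a very large number of $k$-dimensional \emph{sheets}, which are not minimal but whose average is a stationary varifold. Where sheets cross, we join them by small minimal \emph{junctions} of size $a$. A junction pulls on each of its sheets with a force of order $a^{k-1}$. We place the junctions at random so that these forces cancel the mean curvature of every sheet. In the linearized problem a junction acts as a stiff spring. The springs force the sheets to move together along an ambient vector field, which then solves an elliptic system on $M$.

This mechanism fails at $\partial M$. All sheets ending there contain the normal direction, so a junction between them can slide. We therefore leave a fixed neighborhood of $\partial M$ free of junctions. There the sheets are exactly minimal and close to half-catenoids. This causes three difficulties.

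First, stationarity and non-degeneracy must be achieved without moving these minimal pieces. We do this by a convexity argument.

Second, the limiting linear problem is a nonlocal transmission problem, and near $\partial M$ nothing relates a sheet to its neighbors. We prove an estimate along single sheets, sum it in $L^p$, and combine it with a Liouville theorem.

Third, solutions of the transmission problem have kinks, so only deformations of slope $o(\sqrt a)$ can be allowed. The errors in the individual forces are much larger than $\sqrt a$. The forces of one junction do, however, add up to zero with high accuracy, and we write the equation in a form that keeps this cancellation.

Several tools are borrowed. Gluing with small necks and balancing is due to Kapouleas \cite{Kap}, and our junction is in the spirit of Fakhi--Pacard \cite{FP}. Inner and outer equations are used as in \cite{dPKW}. Closing up a large equidistributed supply of pieces recalls Kahn--Markovic \cite{KM}. The linear theory uses blow-up as in \cite{AL,Simon} and velocity averaging as in \cite{GLPS}. Corollary \ref{C:emb} follows White \cite{White}.

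\medskip
\noindent\textbf{Organization of the paper.} Section \ref{S:prelim} describes the junction, Section \ref{S:design} constructs the sheets, and Section \ref{S:links} places the junctions. Section \ref{S:linear} contains the linear theory, and Section \ref{S:proof} proves the main results. The junction is constructed in the appendix.

\section{Definitions and preliminary results}\label{S:prelim}

In this section we fix notation and describe the junction and its deformations.

\subsection{Notation}

Put $t=\dist(\cdot,\partial M)$ and $\nu=-\nabla t$. A small number $t_0>0$ is fixed in Section \ref{S:design}. We call $M_0=\{t\ge t_0\}$ the \emph{core} and $\partial M_0$ the \emph{interface}. Let $\K$ be the space of Killing fields of $M$ tangent to $\partial M$, and let $e(X)$ be the symmetric part of $\nabla X$. We write $A\lesssim B$ for $A\le CB$ with $C$ independent of the small parameter in use.

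For an immersion $f$ of a $k$-manifold with a reference measure, the first variation of area is $\int\E(f)\cdot Z$ plus a boundary term. Thus $\E(f)$ is $-H$ times the Jacobian. It is orthogonal to $df$, and in coordinates it is a quasilinear operator in divergence form.

Let $\Exp$ be the exponential map of a metric which equals $g$ on $\{t>t_0/4\}$ and makes $\partial M$ totally geodesic. Suppose $\si$ is minimal outside $M_0$ and orthogonal to $\partial M$. Let $W,Z$ be fields along $\si$ which are normal near $\partial\si$, with normal parts $u,\psi$. Writing $\Exp W$ as a normal graph to second order shows that the Hessian of $W\mapsto|\Exp W|$ is
\begin{equation}\label{E:hess}
\delta^2\si(W,Z)=\int_\si\big(\nabla u\cdot\nabla\psi+H\cdot\nabla_{W^\top}\psi+H\cdot\nabla_{Z^\top}u+R(W,Z)\big)-\int_{\partial\si}\mathrm{II}(u,\psi).
\end{equation}
Here $\nabla$ is the normal connection, $\mathrm{II}$ is the second fundamental form of $\partial M$, and $R$ is a tensor which depends only on $u,\psi$ where $\si$ is minimal.

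\subsection{The junction}

Let $G$ be a complete minimal $k$-submanifold of $\R^N$ whose ends are graphs $o_i+y+v_i(y)$, with $y$ in a $k$-plane $T_i$, $o_i\in T_i^\perp$ and $v_i=O(|y|^{2-k})$. On each end a bounded Jacobi field $u$ has a \emph{limit} $h_i\in T_i^\perp$ and a \emph{flux} $\phi_i=\lim_{R\to\infty}\int_{|y|=R}\partial_ru\in T_i^\perp$.

\begin{proposition}\label{P:junction}
There is such an immersed $G\subset\R^{k+1}\subset\R^N$ with $n=2k+2$ ends, asymptotic to distinct affine planes, with the following properties. Each coordinate hyperplane of $\R^{k+1}$ occurs twice among the $T_i$. Every bounded Jacobi field satisfies $\sum_ih_i\cdot\phi_i\ge0$, with equality only if $u=Y^\perp$ for a constant vector $Y$.
\end{proposition}

The proof is in Appendix \ref{A}. Since $\bigcap T_i=0$, no non-zero Jacobi field of $G$ decays on all ends.

\subsection{Attaching the junction to given sheets}

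Let $f_0$ be the immersion of $G$. Use a reference measure equal to $dy$ on the ends. Let $\zeta_i$ be a cutoff supported on the $i$-th end and equal to $1$ for $|y|\ge R_0$. Fix $p>k$ and $\ga\in(0,1)$. For functions on $G$ or $T_i$, let $\|\cdot\|_{j,\beta}$ be the supremum, over dyadic regions $1+|y|\sim R$, of $R^{-\beta}$ times the scale-invariant $W^{j,p}$ norm.

A \emph{datum} consists of maps $\omega_i:T_i\to\R^N$ and a metric $\g$ on $\R^N$. Its norm is $\sum\|\omega_i\|_{2,1}+\sum_{l\le5}\sup(1+|y|)^l|\nabla^l(\g-g_{\R^N})|$. Given a normal field $v$ on $G$, put
\[
f_i=o_i+y+\omega_i,\qquad f=f_0+\textstyle\sum\zeta_i\omega_i+v,\qquad V_i=v_i+v,
\]
so that $f=f_i+V_i$ for $|y|\ge R_0$. The \emph{inner equation} is
\begin{equation}\label{E:inner}
\big[\E_\g(f)-\textstyle\sum_i\zeta_i\E_\g(f_i)\big]^\perp=0,
\end{equation}
where $\perp$ refers to $f_0$. Let $F_i$ be the integral of the outward conormal of $f$ over $\{|y|=R_0\}$, minus the same integral for $f_i$.

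A \emph{configuration} is a list $(y_i,T_i')_{i\le n}$ of points and $k$-planes. It is \emph{$\ep$-admissible} if $|y_i-o_i|+\dist(T_i',T_i)<\ep$ for all $i$. It defines an \emph{affine datum} $A$, in which $\g$ is Euclidean and $f_i$ is the graph parametrization of $y_i+T_i'$.

\begin{lemma}\label{L:inner}
There is $\ep_0>0$, independent of $p$ and $\ga$, with the following properties.
\begin{itemize}
\item[(i)] In a uniform neighborhood of the $3\ep_0$-admissible affine data, \eqref{E:inner} has a locally unique solution with $\|v\|_{2,2-k+\ga}\le C$. Both $v$ and the $F_i$ are $C^2$ functions of the datum.
\item[(ii)] For such an affine datum, $F_i\perp T_i'$. The derivative of $(F_i)$ under translations of the planes is a symmetric matrix $S\ge0$ on $\bigoplus T_i'^\perp$, whose kernel is $\{(Y^{\perp})_i:Y\in\R^N\}$. Any $n-1$ of the $T_i'$ meet only in $0$.
\item[(iii)] Let $R$ be large. Suppose that on $\{|y|\le 2R\}$ the number $\mathfrak e$ bounds $|\nabla\g|+R|\nabla^2\g|$ and the dyadic $L^p$ means of $\E_\g(f_i)$. Let $\chi_R$ be a standard cutoff, equal to $1$ near $\{|y|\le R/2\}$ and $0$ for $|y|\ge R$. Put
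\[
b_i=1_{\{|y|\ge R/2\}}\big(\E_\g(f_i+\chi_RV_i)-\E_\g(f_i)\big).
\]
Then the $L^p$ mean of $b_i$ on $\{|y|\le R\}$ is $O(R^{\ga-k})$, and
\[
\Big|\int b_i-F_i\Big|+\Big|\sum_i\int b_i\Big|\le C\mathfrak eR^{1+\ga}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $\beta=2-k+\ga$. Rescale a dyadic region of radius $R$ to unit size. There the left side of \eqref{E:inner} is the difference of one quasilinear operator at $f_i+V_i$ and at $f_i$, and $V_i$ has size $R^{\beta-1}$. So it is a $C^2$ map of the datum and $v$ into the space with norm $\|\cdot\|_{0,\beta-2}$.

At the zero datum its derivative in $v$ is the Jacobi operator. This has index zero because $2-k<\beta<0$, and it is injective by Proposition \ref{P:junction}. The implicit function theorem, for one choice of $(p,\ga)$, gives minimal immersions $G(A)$ for small affine $A$. They have no decaying Jacobi fields, and their ends approach their planes at the rate $|y|^{2-k}$. Applying the implicit function theorem at each $G(A)$ gives (i) for all $(p,\ga)$.

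Translating the planes by $(h_i)$ produces the Jacobi field of $G(A)$ with limits $h_i$, and its fluxes are $(Sh)_i$. Hence $S$ is symmetric by Green's formula and annihilates constant vectors. It is positive on their complement when $A=0$, and so for small $A$. This proves (ii).

The first claim of (iii) follows from (i). The bracket in \eqref{E:inner} is tangent to $G$. Pair it with $df$ and use $\E(f)\perp df$ and $\E(f_i)\perp df_i$. This gives
\begin{equation}\label{E:tang}
\big|\E_\g(f)-\textstyle\sum\zeta_i\E_\g(f_i)\big|\le C(1+|y|)^{1-k+\ga}\sum\zeta_i|\E_\g(f_i)|.
\end{equation}
The non-divergence terms of $\E_\g(f_i+\chi_RV_i)-\E_\g(f_i)$ are $O(\mathfrak e|y|^{1-k+\ga})$. The divergence theorem on $\{|y|\ge R_0\}$ now bounds $\int b_i-F_i$. On the compact part it gives $\sum F_i=O(\mathfrak e)$.
\end{proof}

\section{Stationary families of sheets}\label{S:design}

In this section we construct a continuous family of sheets whose average is stationary, non-degenerate and nearly uniform (Proposition \ref{P:design}).

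\subsection{Collars and designs}

Consider the half-catenoids in $\{x_N\ge0\}$ whose waist, of radius $R$, lies in $\{x_N=0\}$. At height $1$ their angle with the horizontal is a function of $R$ with non-zero derivative, and it takes all values in $(0,\pi/2)$. Every $k$-plane making such an angle is tangent to one of them. Impose on Jacobi fields the Neumann condition at the waist and the Dirichlet condition at height $s$. By separation of variables, a non-zero solution exists only if the dilation field vanishes at height $s$, and this happens for isolated values of $R/s$.

We can therefore fix $\eta>0$ and finitely many compact intervals of radii so that, for every $s\in[1,1+\eta]$, this problem is non-degenerate and the tangent planes at height $s$ are $\ep_0/4$-dense.

For small $t_0$, apply the implicit function theorem in Fermi coordinates rescaled by $t_0$. Each point of $\partial M$, frame and radius then gives a minimal annulus in $\{t\le(1+\eta)t_0\}$ which is orthogonal to $\partial M$. We call it a \emph{collar}. Collars depend smoothly on their parameters and are transversal to the level sets of $t$. On their parts $\{t\le t_0\}$, the Jacobi equation with the free boundary condition on $\partial M$ and Dirichlet data on $\partial M_0$ is uniquely solvable.

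\begin{definition}
A \emph{family} is a smooth finite-dimensional family of compact connected immersed $k$-manifolds $\si$, called \emph{sheets}, with a smooth compactly supported measure $\mu\ge0$ on the parameters. We require:
\begin{itemize}
\item each sheet is either closed and contained in $\operatorname{int}M_0$, or is the union of the part $\{t\le s\}$ of a collar, $s>t_0$, with a cap in $\operatorname{int}M_0$;
\item the Gauss map from the space $\I$ of pointed sheets to $\Gr_k(M)$ is a submersion over a neighborhood of $M_0$.
\end{itemize}
A \emph{smooth design} is a finite sum of families. Fix a large integer $j$. A \emph{design} is a finite sum of images of families under diffeomorphisms $(\Exp X)^{-1}$, with $X\in H^{j+2}_0(M_0)$ small.
\end{definition}

For $\xi\in\I$ let $\iota(\xi)$, $T(\xi)$ and $H(\xi)$ be the point, the tangent plane and the mean curvature. Let $\m$ be the product of area and $\mu$. Over $M_0$ it disintegrates as $dx\,d\m_x$, with $\m_x$ a measure on $\I_x=\iota^{-1}(x)$.

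We write $V$ both for a design and for its varifold, and $\M(V)$ for its mass. The first variation $\delta V$ lies in the annihilator $\K^\perp\subset H^j_0(M_0)$ of $\K$. A design is \emph{stationary} if $\delta V=0$. It is \emph{full} if, for every $x\in M_0$, every ball of radius $\ep_0/2$ in $\Gr_k(T_xM)$ has positive $\m_x$-measure.

There are two sources of families. The first is to place a copy of a small ellipsoid in normal coordinates at each frame. If we shrink the ellipsoid and then flatten it to a disc, these families approximate in $C^\infty$ any smooth non-negative density with compact support in $\Gr_k(\operatorname{int}M_0)$. The second is to cap off the collars, adding parameters that move the caps. Near $\partial M_0$ the Gauss map of the collars is already a submersion. Together these give a full smooth design with embedded sheets.

\subsection{Balancing}

\begin{lemma}\label{L:dual}
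Let $t_0$ be small. Let $Z$ be a distributional vector field on $\operatorname{int}M_0$ with $\delta V(Z)\ge-\M(V)$ for all smooth designs $V$. After subtracting an element of $\K$,
\[
\int_{\operatorname{int}M_0}|Z|+|e(Z)|\le C,\qquad \Div Z\ge-\frac Nk,\qquad\int_{\operatorname{int}M_0}\Div Z\le o(1)
\]
as $t_0\to0$. In particular, if $\delta V(Z)\ge0$ for all smooth designs, then $Z\in\K$.
\end{lemma}

\begin{proof}
The ellipsoids give $\tr_Te(Z)\ge-1$ for every $k$-plane $T$. Since $k<N$, it follows that $e(Z)$ is a measure, $\Div Z\ge-N/k$, and $|e(Z)|\le C(\Div Z+C)$.

Next take the collars of one radius, with all frames, and weight their base points by a smooth $P\ge0$. Cut them at $t=s$, cap them by discs inside $\{t=s\}$, and average over $s\in(t_0,(1+\eta)t_0)$ with a smooth weight. The base point and $s$ move each point of a cap submersively. So the first variation is smooth, and it is a $C^\infty_c$ limit of first variations of families with rounded corners.

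In the Euclidean model, symmetry shows that this first variation is a positive multiple of $-\nu$ on each level set. In $M$ it is therefore a positive multiple of $-P\nu+o(1)\|P\|_{C^1}$. With the same normalization the mass is $O(t_0)\|P\|_{C^0}$. Hence for almost every $s$,
\begin{equation}\label{E:flux}
\int_{t=s}PZ\cdot\nu\le o(1)\|P\|_{C^1}\Big(1+\int_{t=s}|Z|\Big).
\end{equation}

Make $Z$ orthogonal to $\K$ on a fixed interior ball, and put $\Lambda=\int_{t>s}|Z|+|e(Z)|$. Fields of bounded deformation have $L^1$ traces and embed compactly in $L^1$ \cite{Temam}. Taking $P=1$ gives $\int_{t>s}\Div Z\le o(1)(1+\Lambda)$.

Suppose $\Lambda\to\infty$ along a sequence $t_0\to0$. Then $Z/\Lambda$ and its traces converge to a non-zero Killing field $K$ of $M$. By \eqref{E:flux}, $K\cdot\nu\le0$ on $\partial M$. Since $\int_{\partial M}K\cdot\nu=0$, we get $K\in\K$, contrary to the normalization. So $\Lambda\le C$, and we let $s\downarrow t_0$. For the last statement, apply the bound to large multiples of $Z$.
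\end{proof}

\begin{lemma}\label{L:open}
There is a full smooth design $V_0=\sum_lV_l$ with the following property. For every small $f\in\K^\perp$ there is a full design $V_0(f)$ with $\delta V_0(f)=\delta V_0+f$. It is obtained by multiplying each $V_l$ by a constant $1+c_l$ and moving it by $(\Exp X_l)^{-1}$, where $|c_l|+\|X_l\|_{H^{j+2}}\le C\|f\|_{H^j}$. Moreover, every element of $\K^\perp$ is the first variation of a design.
\end{lemma}

\begin{proof}
Split a full smooth design with embedded sheets into summands $V_l$, using a fine partition of unity on the parameters. The map $(c_l,X_l)\mapsto\delta V\in\K^\perp$ is smooth. Its derivative in $X_l$ is a second order operator $J_l$ with symbol $\int|\kappa_T|^2P_{T^\perp}\,dV_{l,x}(T)$, up to sign. Here $\kappa_T$ is the projection of the covector $\kappa$ to $T$.

Suppose that complex vectors $\kappa,Z$ satisfy $(\kappa_T\cdot\kappa_T)P_{T^\perp}Z=0$ for an open set of planes $T$. By analyticity in $T$, either $\kappa=0$ or $Z=0$. Finitely many planes suffice for this conclusion, and it is stable under perturbation. So for a fine partition the system $(J_l^*)_l$ has injective complex symbol.

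By the Nullstellensatz, as in \cite{Smith}, all derivatives of $Z$ of some order $r$ are locally combinations of derivatives of order $r-2$ of the $J_l^*Z$, up to lower order terms. Iterating Ne\v cas' inequality $\|Z\|_{H^{-i}}\lesssim\|\nabla Z\|_{H^{-i-1}}+\|Z\|_{H^{-i-1}}$ \cite{Necas} on $M_0$ gives
\[
\|Z\|_{H^{-j}}\le C\textstyle\sum_l\|J_l^*Z\|_{H^{-j-2}}+C\|Z\|_{H^{-j-1}}.
\]
Thus $\sum J_l$ has closed range of finite codimension in $H^j_0$.

By Lemma \ref{L:dual}, first variations of smooth designs span a dense subspace of $\K^\perp$. After adding finitely many summands to $V_0$, the derivative in $(c_l,X_l)$ is onto, and the first claim follows.

The first variations of all designs thus form a convex cone with non-empty interior in $\K^\perp$. By Lemma \ref{L:dual} it has no supporting hyperplane, so it is the whole space.
\end{proof}

\subsection{Non-degeneracy}

Given $X\in H^1(M_0)$, extend its restriction to each sheet across the collar so that the normal part is a Jacobi field with the free boundary condition. Call the result $X^\sharp$, and put
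\[
Q_V(X,Z)=\int\delta^2\si(X^\sharp,Z^\sharp)\,d\mu(\si).
\]
This form is linear in $V$.

A matrix which preserves an open set of $k$-planes is scalar. So if $V$ is full, $\int|(\nabla_TX)^\perp|^2d\m_x$ controls the trace-free part of $\nabla X$. By Korn's inequality \cite{Dain}, this part together with $\|X\|_{L^2}$ controls $\|X\|_{H^1}$. Hence $Q_V$ is coercive up to a compact form. If $V$ is stationary, the kernel of $Q_V$ contains $\K$. We call $V$ \emph{non-degenerate} if the kernel equals $\K$.

\begin{proposition}\label{P:design}
For small $t_0$ there is a full, stationary, non-degenerate design. It can be chosen to converge to the uniform measure on $\Gr_k(M)$ as $t_0\to0$.
\end{proposition}

\begin{proof}
\textbf{Step 1:} \emph{Homothetic fields.} Let $\mathcal H$ be the space of fields on $M_0$ with $e(X)=cg$, $c$ constant. Its dimension is finite and monotone in $t_0$. So for small $t_0$ all its elements extend homothetically to $M$.

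For $X\in\mathcal H$, the field $X^\perp$ is a Jacobi field on each collar. Let $A_\si(X)$ be the conormal derivative of $(X^\sharp-X)^\perp$ along $\si\cap\partial M_0$. Put $A_V=\int A_\si\,d\mu$, so that $A_V(X)$ is an absolutely continuous vector measure on $\partial M_0$. Homotheties preserve stationarity, so $Q_V(X,\cdot)=A_V(X)$ when $V$ is stationary.

Suppose $A_\si(X)=0$ for all collars. By unique continuation, $X^\perp$ satisfies the linearized free boundary condition on each of them. With $\phi=X\cdot\nu$, this condition reads $(\nabla^{\partial M}\phi)^\perp=\pm\phi\,\mathrm{II}_\si(\nu,\nu)$. On a collar $\mathrm{II}_\si(\nu,\nu)\neq0$, so evaluating at a maximum of $|\phi|$ gives $\phi\equiv0$. The divergence theorem then gives $c=0$, so $X\in\K$.

Hence, for $X\notin\K$, the measures $A_V(X)$ approximate a non-zero measure on a single $(k-1)$-sphere. They therefore span an infinite-dimensional space.

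Choose $V'$ with $V_0+V'$ stationary. Let $\mathcal A$ be the finite-dimensional span of $A_{V'}(\mathcal H)$ and the $A_{V_l}(\mathcal H)$. Choose a smooth $V''$ for which $A_{V''}$, taken modulo $\mathcal A$, has maximal rank on $\mathcal H/\K$. It is injective, since otherwise adding a small multiple of another design would raise the rank. For small $\tau>0$, the design $V=V_0(-\tau\delta V'')+V'+\tau V''$ is full and stationary, and $A_V$ is injective on $\mathcal H/\K$.

\smallskip
\textbf{Step 2:} \emph{Minimal nullity.} Among full stationary designs with this injectivity, choose $V$ of least nullity, and let $X\in\ker Q_V$. Then $Q_U(X,X)=0$ for every stationary design $U$. Otherwise $V+\tau U$ would have smaller nullity for small $\tau>0$.

Let $\theta$ be a smooth compactly supported signed density on $\Gr_k(\operatorname{int}M_0)$ with $\int P_T\,\theta(x,T)\,dT=0$ for all $x$. Write $\theta=\theta_+-\theta_-$ with $\theta_\pm\ge0$ smooth and compactly supported. Then $\delta\theta_+=\delta\theta_-$.

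Approximate $\theta_\pm$ by smooth designs $U^i_\pm$, and choose $U'$ with $\delta\theta_\pm+\delta V_0+\delta U'=0$. The designs $U^i_\pm+V_0(\delta\theta_\pm-\delta U_\pm^i)+U'$ are stationary. Subtract their forms at $X$ and let $i\to\infty$. The terms of the second variation which are linear in $P_T$ drop out, and we obtain
\[
\int\theta\,\big[(\tr_Te)^2-2|e|_{T\times T}|^2\big]=0,\qquad e=e(X).
\]
So at almost every point the bracket is a linear function of $P_T$.

Let $T$ be spanned by $\cos\vartheta\,v_1+\sin\vartheta\,v_2$ and $v_3,\dots,v_{k+1}$, where the $v_i$ are orthonormal eigenvectors of $e$ with eigenvalues $\lambda_i$. The coefficient of $\cos4\vartheta$ in the bracket is $-(\lambda_1-\lambda_2)^2/8$, and it must vanish. Hence $e(X)=\lambda g$ for a function $\lambda$.

For compactly supported $Z$, stationarity now gives $0=Q_V(X,Z)=k\int Z\cdot(\nabla\lambda)^\perp\,dV$. So $\lambda$ is constant, and $X\in\K$ by Step 1. Thus $V$ is non-degenerate.

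\smallskip
\textbf{Step 3:} \emph{Uniformity.} On $\K^\perp$ put $\mathfrak p(f)=\inf\{\M(U):\delta U=f\}$. By Lemma \ref{L:open}, $\mathfrak p$ is finite, sublinear and continuous. Let $0\le\chi\le1$ have compact support in $\operatorname{int}M_0$ and equal $1$ on $\{t\ge2t_0\}$. Let $U_\chi$ be a smooth design, supported in $\operatorname{int}M_0$, whose density is $\chi+o(1)$.

By the Hahn--Banach theorem, $\mathfrak p(-\delta U_\chi)=\delta U_\chi(Z)$ for some $Z$ as in Lemma \ref{L:dual}. Up to $o(1)$, this is a positive multiple of $\int\chi\Div Z$, which is at most $o(1)$ by that lemma. So there is a stationary design $U=U_\chi+U'$ with $\M(U')=o(1)$.

The forms $Q_U+\tau Q_V$, $\tau>0$, are an analytic Fredholm family on $H^1/\K$, invertible for large $\tau$. Hence $U+\tau V$ is non-degenerate for arbitrarily small $\tau>0$.
\end{proof}

From now on we fix such a design, with $\mu$ a probability measure. Constants may depend on it. We call points of $\I_x$ \emph{labels}, and we use only labels in the support of the design.

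\section{Placing the junctions}\label{S:links}

In this section we choose finitely many sheets and the places where they are joined.

\subsection{The limiting forces}

Fix $x\in M_0$. A frame $\varphi:\R^N\to T_xM$, points $y_i\in\R^N$ and labels $\xi_i\in\I_x$ give a configuration $(y_i,\varphi^{-1}T(\xi_i))$. If it is admissible, we transport its $F_i$ and $S$ to $T_xM$ by $\varphi$. For a weight $\lambda(\varphi,y,\xi)$ supported on admissible configurations, define a normal field $F^\lambda$ and an operator $S^\lambda$ on $\I_x$ by
\begin{align*}
\int F^\lambda\cdot\psi\,d\m_x&=\int\textstyle\sum_iF_i\cdot\psi(\xi_i)\;\lambda\,d\varphi\,dy\,d\m_x^n,\\
\int S^\lambda u\cdot\psi\,d\m_x&=\int\textstyle\sum_{i,l}S_{il}u(\xi_l)\cdot\psi(\xi_i)\;\lambda\,d\varphi\,dy\,d\m_x^n.
\end{align*}

\begin{lemma}\label{L:weight}
There is a weight $\lambda\ge0$, Lipschitz in all variables including $x$, with $F^\lambda=H$. The operator $\bar S=S^\lambda$ is non-negative and has kernel $\{Y^\perp:Y\in T_xM\}$. It has the form $\bar S=D-\mathsf C$, where $D\ge c>0$ is a symmetric matrix function and $\mathsf C$ is an integral operator with Lipschitz kernel.
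\end{lemma}

\begin{proof}
Let $\lambda_0\ge0$ be a smooth function of the configuration, positive on the $\ep_0$-admissible ones and supported on the $2\ep_0$-admissible ones. The terms $i=l$ of $S^{\lambda_0}$ are bounded below, because $S_{ii}>0$ and the design is full. The other terms form an integral operator.

Suppose $S^{\lambda_0}u=0$. For almost every $\varphi$ and almost every admissible tuple of labels, $u(\xi_i)=Y^\perp$ for a single vector $Y$. Any $n-1$ ends determine $Y$. Changing one label at a time shows that $Y$ depends only on $\varphi$. Nearby frames share a set of tuples of positive measure, so $Y$ is locally constant in $\varphi$. Hence $u=Y^\perp$.

Stationarity says that $H$ is orthogonal to this kernel. So $H=S^{\lambda_0}z$ for some $z$, which is Lipschitz in $(x,\xi)$ since the kernel has constant dimension. Put $\lambda_1=-\sum_l\varphi^{-1}z(\xi_l)\cdot\nabla_{y_l}\lambda_0$. Integration by parts gives $F^{\lambda_1}=S^{\lambda_0}z=H$.

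A weight depending only on the configuration has zero force, because $\varphi\mapsto-\varphi$ reverses every $F_i$. Add a large weight of this kind to $\lambda_1$, so that the sum is at least $\lambda_0$.
\end{proof}

\subsection{Random links}

Let $\ga>0$ be small, depending only on $k$. For $a\to0$ we use the scales
\begin{equation}\label{E:scales}
s=a^{1-1/k},\qquad d=sa^{\ga},\qquad\rho=sa^{-\ga},\qquad h=\sqrt a .
\end{equation}
Since $k\ge3$, we have $a\ll d\ll s\ll\rho\le a^{1/7}h$.

Choose $m$ sheets, $a^{-N}\le m\le a^{-C}$, and let $\m_a$ be $1/m$ times their total area measure. We choose them so that $\m_a$ and $\m$ differ by at most $a^{100nN}$ on functions of Lipschitz norm $1$. This error is negligible in all uses below. From now on, integrals and norms on the sheets refer to $\m_a$.

A \emph{link} consists of a point $x$ with $t(x)\ge t_0+2\rho$, a frame $\varphi$ at $x$, and points $\xi_1,\dots,\xi_n$ of the chosen sheets, called its \emph{ends}. In the normal coordinates given by $(x,\varphi)$, rescaled by $1/a$, the positions and tangent planes of the ends must form an admissible configuration. A link thus has forces $F_i$ and a matrix $S$.

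Let $\Av u(\xi)$ be the average of a normal field $u$ against a smooth bump on the intrinsic $\rho$-disc about $\xi$. For a finite set of links define
\begin{align*}
\int\mathbf F\cdot\psi&=\frac{a^{k-1}}m\sum_{\rm links}\sum_iF_i\cdot\Av\psi(\xi_i),\\
\int\bS u\cdot\psi&=\frac{a^{k-1}}m\sum_{\rm links}\sum_{i,l}S_{il}\Av u(\xi_l)\cdot\Av\psi(\xi_i).
\end{align*}

We draw links independently from the measure
\[
m\,a^{1-k-nN}\,\lambda\,dx\,d\varphi\,d\m_a^n,
\]
normalized, taking as many as its total mass, rounded up. Here $\lambda$ is extended to nearby labels. Call $\{t_0\le t\le t_0+4\rho\}$ the \emph{layer}.

The expectation of $\bS$ has the form $\Av^*(D_a-\mathsf C_a)\Av$. The function $D_a$ is bounded, and it equals $D+O(a)$ in $M_0$ off the layer. The kernel of $\mathsf C_a$ is $a^{-N}K_a(\xi;\xi',(\iota\xi'-\iota\xi)/a)$, where $K_a$ is uniformly Lipschitz and uniformly compactly supported in its last two variables. Off the layer, integrating $K_a$ in the last variable gives the kernel of $\mathsf C$, up to $O(a)$.

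\begin{proposition}\label{P:links}
For small $a$ there is a set of links such that
\begin{itemize}
\item[(i)] distinct ends on one sheet are at intrinsic distance at least $10d$, and each $\rho$-disc contains at most $C(\rho/s)^k$ ends;
\item[(ii)] $|\mathbf F-H|\le Ca^\ga$ on every sheet;
\item[(iii)] $\|\bS-\Av^*(D_a-\mathsf C_a)\Av\|_{L^p\to L^p}\le Ca^{2\ga/p}$ for $2\le p<\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
The expected number of ends in a $\rho$-disc is at most $CL$, where $L=(\rho/s)^k=a^{-k\ga}$. The expectation of $\mathbf F$ is $H+O(\rho+a/\rho)$. Indeed, $H=O(\rho)$ in the layer, and the cutoff in $x$ disturbs the balance only in a strip of width $O(a)$.

Each link contributes $O(1/L)$ to $\mathbf F$. Chernoff's inequality on a net of polynomial size therefore gives (ii) and the count in (i), with probability tending to $1$.

The operator $\bS$ is a sum of independent non-negative operators of $L^2$ norm $O(1/L)$, with bounded expectation. Up to negligible errors they act on a fixed space of dimension $a^{-C}$. By the matrix Bernstein inequality \cite{Tropp}, a deviation of size $a^\ga$ has probability at most $a^{-C}\exp(-cLa^{2\ga})\to0$. The operators are bounded on $L^\infty$, so interpolation gives (iii).

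It remains to separate the ends. Two ends of one link have different affine tangent planes at scale $a$, so they are not within $10d$ on a sheet. Delete every link having an end within $10d$ of an end of an earlier link.

With high probability, for each $x$, at most $Cms^{-k}d^ka^{N-k}$ ends lie within intrinsic distance $10d$ of $B_{Ca}(x)$. Each of them blocks measure at most $Ca^k/m$ in that ball, so a fraction $O((d/s)^k)$ of the ball is blocked. The same holds for each $\rho$-disc.

Reveal the links in order. As long as these bounds hold, the conditional probabilities of deleting a link with an end in a given $\rho$-disc add up to $O(L(d/s)^k)=O(1)$. So with high probability no disc loses more than $\log^2a$ ends. This changes $\mathbf F$ and $\bS$ by $O(L^{-1}\log^2a)=o(a^\ga)$.
\end{proof}

We fix these links. The operator $\bS$ is non-negative, is supported in $M_0$, and has range $O(\rho)$. For an ambient field $Z$, at each link,
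\begin{equation}\label{E:kill}
\big|S(\Av Z^\perp(\xi_i))_i\big|\le C\rho\sup_{B_{C\rho}(x)}(|Z|+|\nabla Z|).
\end{equation}

\section{The linear theory}\label{S:linear}

In this section we invert the linearized problem, losing only an arbitrarily small power of $a$ (Theorem \ref{T:linear}). Fix $p>4N$, and put $p'=p/(p-1)$ and $\alpha=1-2N/p$.

\subsection{The linear problem}

Let $u$ be a normal field on the sheets, and let $\beta\ge0$ be a fixed bump function. For $x\in M_0$, let $X_u(x)$ be the vector $Y$ which minimizes
\[
\int_{\iota^{-1}M_0}\beta(\dist(x,\iota)/h)\,|u-Y^\perp|^2 .
\]
Here and below, a vector $Y$ is extended as a constant in normal coordinates. Extend $X_u$ to $M$ by a fixed reflection operator which is bounded on $L^q$, $W^{1,q}$ and $W^{2,q}$ for all $q$ and has support in $\{t>t_0/2\}$. Put
\[
w_u=u-X_u^\perp,\qquad\hat u=X_u+w_u=u+X_u^\top .
\]

Let $\Pi$ be the orthogonal projection in $L^2(\iota^{-1}M_0)$ onto the normal parts of $\K$. Define
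\[
Q(u,\psi)=\frac1m\sum_\si\delta^2\si(\hat u,\hat\psi)+\frac1a\int\bS u\cdot\psi+\int_{\iota^{-1}M_0}\Pi u\cdot\psi .
\]
With $X^*(x)=\sup_{B_h(x)}(|X|+|\nabla X|)$, the norms for solutions and for test fields are
\begin{align*}
\|u\|_{\mathcal S}&=\|u\|_{W^{1,p}}+\|X_u\|_{C^1}+h^{-1}\|w_u\|_{L^p(\iota^{-1}M_0)},\\
\|\psi\|_{\mathcal T}&=\|\psi\|_{W^{1,p'}}+\|X_\psi^*\|_{L^{p'}(M)}+h^{-1}\|w_\psi\|_{L^{p'}(\iota^{-1}M_0)} .
\end{align*}
Let $\|\cdot\|_*$ be the norm dual to $\|\cdot\|_{\mathcal T}$.

\begin{theorem}\label{T:linear}
For small $a$, the equation $Q(u,\cdot)=\F$ has a unique solution, and $\|u\|_{\mathcal S}\le Ca^{-2N/p}\|\F\|_*$.
\end{theorem}

\subsection{An estimate on one sheet}

Let $D_R$ denote intrinsic discs about a point of $\si\cap M_0$, and let $r_1>0$ be small and fixed.

\begin{lemma}\label{L:sheet}
Suppose $-\Delta v+a^{-1}1_{M_0}Dv=\Div P+f+a^{-1}q$ on $D_{r_1}$, with $q$ supported in $M_0$. For $h\le r\le r_1/2$,
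\[
\sup_{D_r}|v|\lesssim r\,r_1^{-1-k/p}\|v\|_{L^p(D_{r_1})}+\sum_R\frac rR\Big(R^{1-k/p}\|(P,f)\|_{L^p(D_R)}+[q]_R\Big).
\]
The sum is over $R=2^{-i}r_1\ge r$, and $[q]_R$ is the infimum of
\[
\|q_1\|_{L^\infty}+h^{-k/p}\|q_2\|_{L^p}+h^{-2k/p}\|q_3\|_{L^{p/2}}
\]
over decompositions $q=q_1+q_2+q_3$ on $D_R$.
\end{lemma}

\begin{proof}
By Kato's inequality, the Dirichlet Green operator of the system is dominated by the scalar Green operator $\Gamma$ of $-\Delta+ca^{-1}1_{M_0}$. Put $z=t_0-t$. Sheets cross the interface transversally, so comparison with functions of $z$ gives
\begin{equation}\label{E:green}
\Gamma(1_{M_0})\lesssim a,\qquad\Gamma(1_{\{z\le R\}})\lesssim R(h+z_+)\quad(R\ge h).
\end{equation}
For the second bound one can use $CRh(1+e^{c'z/h})$ for $z\le0$, continued by a concave function with second derivative $-C'$ on $[0,R]$. The first bound is the case $R=h$.

The kernel of $\Gamma$ is at most $C\dist^{2-k}$. Together with the first bound in \eqref{E:green}, this shows that a source $a^{-1}q$ supported in $D_R$ produces a solution bounded by $C[q]_R$.

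A source $\Div P+f$ supported in $D_R$ produces one bounded by $CR^{1-k/p}\|(P,f)\|_p$. To see this, solve first without the potential, and treat the remainder as a bounded $q$.

If $v$ solves the homogeneous equation on $D_R$, then
\begin{equation}\label{E:decay}
\sup_{D_r}|v|\lesssim\frac rR\sup_{D_R}|v|.
\end{equation}
Indeed, normalize the right supremum to $1$. Let $\phi$ be a cutoff equal to $0$ on $D_{R/2}$ and $1$ outside $D_R$. Then $|v|\le\phi+\Gamma|\Delta\phi|$, and the second bound in \eqref{E:green} applies.

Now split the sources into dyadic annuli and solve the Dirichlet problem on $D_{r_1}$ for each piece. Apply \eqref{E:decay} to each piece and to the homogeneous remainder.
\end{proof}

\subsection{A Liouville theorem}

Fix $x\in M_0$. Let $U$ be either $\R^N$ or, if $x\in\partial M_0$, the tangent half-space $\{y_N>0\}$. We consider fields $v(y,\xi)\in T(\xi)^\perp$ on $\R^N\times\I_x$. Let $\nabla_\xi$ and $\Delta_\xi$ be the gradient and Laplacian in $y$ along $T(\xi)$. There are two model problems.
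\begin{itemize}
\item[(M1)] $-\Delta_\xi v+1_U\bar Sv=0$.
\item[(M0)] $v=X^\perp$ on $U$ for a continuous $X$; outside $U$, $\Delta_\xi v=0$ with boundary values $X^\perp$; and $\int\Delta_\xi v\,d\m_x=0$ as a distribution on $\R^N$.
\end{itemize}

\begin{lemma}\label{L:liouville}
Let $v$ solve (M1) or (M0). Suppose that on each ball of radius $R\ge1$ centered in $\overline U$, the $L^p$ mean of $v-Y^\perp$ is at most $CR^\alpha$ for some constant $Y$. In case (M0), suppose also that $X$ has finite $C^\alpha$ seminorm. Then $v=Y^\perp$ for one constant $Y$.
\end{lemma}

\begin{proof}
Since $\alpha+(N-k+1)/p<1$, Fubini's theorem shows that $v$ grows sublinearly on almost every plane. So in (M0) it is the Poisson extension of $X^\perp$. Call \emph{tangential} the variables $y'$ along $\partial U$, or all variables if $U=\R^N$.

\smallskip
\textit{Claim 1: A bounded solution of the form $e^{i\kappa\cdot y'}v_0(y_N,\xi)$, with $\kappa\neq0$, vanishes.}

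Test the equation with $\chi(y_N/R)^2\bar v$ and let $R\to\infty$. (If there is no variable $y_N$, no cutoff is needed.) We get $\nabla_\xi v=0$, and $v=Y(y)^\perp$ on $U$. Then $\nabla Y$ preserves an open set of planes, so $Y=Y_0+cy$. This forces $Y=0$ and hence $v=0$.

\smallskip
\textit{Claim 2: $v$ does not depend on $y'$.}

Fix $\kappa\ne0$. Convolve $v$ in $y'$ with a Schwartz function whose Fourier transform is supported in a small ball about $\kappa$. This function has integral zero, so the result $v'$ is uniformly locally in $L^p$ on $\overline U$, together with all its tangential derivatives.

The equation is then a second order ODE in $y_N$, because the planes are transversal to $\partial U$. So the function $q=\mathsf Cv'$ in case (M1), or $q=X'$ in case (M0), is bounded and Lipschitz on $\overline U$. By the maximum principle along planes, $\sup|v'|\lesssim\sup|q|$. In turn, $\operatorname{Lip}q\lesssim\sup|q|$.

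Suppose $v'\ne0$ for a sequence of balls shrinking to $\kappa$. Normalize $\sup|q|=1$, translate to a point where $|q|\ge1/2$, and pass to the limit. We obtain a non-zero solution as in Claim 1, on $U$ or on the whole space. This is impossible.

So the tangential spectrum of $v$ is $\{0\}$, and $v$ is a polynomial in $y'$. Its growth proves the claim.

\smallskip
If $U=\R^N$ we are done. Otherwise $v$ is affine and sublinear in $y_N<0$, hence independent of $y_N$ there. In case (M0), $X$ is affine and sublinear, hence constant.

In case (M1) we have $-\theta v''+\bar Sv=0$ for $y_N>0$ and $v'(0)=0$, where primes now denote derivatives and $\theta(\xi)=|e_N^\top|^2\ge c$. The vector $\int\theta v'\,d\m_x$ is constant, hence zero. So for every $Y$,
\[
\int_0^R\!\!\int\theta|v'|^2+\bar Sv\cdot v=\int\theta\,(v-Y^\perp)\cdot v'\,\Big|_{y_N=R}.
\]
By the hypothesis on unit balls and the ODE, for a suitable $Y$ the right side is at most $C\|v'(R)\|_{L^2}\le C$. Thus the energy is finite. Then $\|v'(R)\|_{L^2}\to0$ along a sequence, and the energy vanishes.
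\end{proof}

\subsection{Proof of Theorem \ref{T:linear}}

For $x\in M_0$ and $h\le r\le r_1$ put
\[
\osc(x,r)=\inf_Y\Big(r^{-N}\int_{\iota^{-1}B_r(x)}|u-Y^\perp|^p\Big)^{1/p},\qquad[u]=\sup_{x,r}r^{-\alpha}\osc(x,r).
\]
If $[u]+\|u\|_p\le1$, the usual comparison of best constants at successive scales gives
\begin{equation}\label{E:camp}
\|X_u\|_{C^\alpha}\lesssim1,\qquad|\nabla X_u|\lesssim h^{\alpha-1},\qquad h^{-N}\int_{\iota^{-1}B_h(x)}|w_u|^p\lesssim h^{\alpha p}\quad(x\in M_0).
\end{equation}

\medskip
\noindent\textbf{Step 1:} \emph{If $Q(u,\cdot)=\F$, then $[u]\lesssim\|u\|_p+\|\F\|_*$.}

Suppose not. Then along a sequence $a\to0$ we have $[u]=1$ and $\|u\|_p+\|\F\|_*\to0$. Choose $x,r$ with $\osc(x,r)\ge r^\alpha/2$. Then $r\to0$. Let $Y$ be the best constant there, and put $v=u-Y^\perp$.

In \eqref{E:hess}, integrate the term $H\cdot\nabla_{Z^\top}u$ by parts. Using \eqref{E:kill}, we find that away from $\partial M$,
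\begin{equation}\label{E:v}
-\Delta v+a^{-1}\bS v=\F',\qquad\|\F'\|_*\le C .
\end{equation}
We have $\|\psi\|_{\mathcal T}\lesssim\|\psi\|_{W^{1,p'}}+h^{-1}\|\psi\|_{L^{p'}(\iota^{-1}M_0)}$. So $\F'=\Div P+f+h^{-1}q_0$, with $P,f,q_0$ bounded in $L^p$ and $q_0$ supported in $M_0$.

Rescale lengths by $r$ and $v$ by $r^\alpha$. Since $1-N/p>\alpha$, the right side of \eqref{E:v} disappears in the limit. Along a subsequence, $v\,\m_a$ converges weakly to a field on $\R^N\times\I_{x_\infty}$, where $x_\infty=\lim x$.

If $r/h$ stays bounded, the limit solves (M1) after a fixed rescaling, by Proposition \ref{P:links}(iii).

If $r/h\to\infty$, the limit solves (M0). Indeed, by \eqref{E:camp} the rescaled $X_u-Y$ converge locally uniformly, and $w_u$ disappears on $U$. The bound on $\osc$ at small scales gives the boundary values. For the last condition in (M0), test \eqref{E:v} with $Z^\perp$, where $Z$ is smooth at scale $r$. By \eqref{E:kill} and \eqref{E:camp}, the spring term has relative size $(\rho/h)(r/h)^{1-\alpha}$. Applying \eqref{E:kill} with radial bumps, for which $\rho$ improves to $a+\rho^2/r$ on such $Z$, we see that this term tends to $0$.

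By Lemma \ref{L:liouville} the limit is constant. After changing $Y$ by $O(r^\alpha)$, we may assume it is zero. We now show that the convergence is strong on $B_r(x)$, which contradicts the choice of $x$ and $r$.

Apply Lemma \ref{L:sheet} to each branch of a sheet meeting $B_r(x)$, with source $\F'+a^{-1}q$, where $q=1_{M_0}Dv-\bS v$. Each such branch has a point of $M_0$ within distance $Cr$, and their total weight is $O(r^{N-k})$. Take the $L^p$ mean over the branches.

The first term of the lemma and the terms from $\F'$ contribute $O(r^{1-N/p})=o(r^\alpha)$. Split $q=q_1+q_2$, with $q_1=1_{M_0}D(X_u-Y)^\perp$. By \eqref{E:kill} and \eqref{E:camp}, $q_2$ has $L^p$ mean $O(h^\alpha)$ on $h$-balls. So the scale $R$ contributes at most a constant times
\begin{equation}\label{E:tail}
\frac rR\sup_{B_{CR}(x)\cap M_0}|X_u-Y|+r^\alpha\Big(\frac hr\Big)^{\alpha-k/p}\Big(\frac rR\Big)^{1-N/p}.
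\end{equation}
The first term is at most $Cr^\alpha(r/R)^{1-\alpha}$. Thus the scales $R\ge\Lambda r$ contribute a small multiple of $r^\alpha$ when $\Lambda$ is large. If $r/h\to\infty$, then \eqref{E:tail} is $o(r^\alpha)$ for each fixed $R/r$, and we are done.

It remains to treat bounded $r/h$ and bounded $R/r$. We work in rescaled units. By \eqref{E:v}, $v$ is locally bounded in $W^{1,p}$ along the sheets. Since $\rho\ll h$, Proposition \ref{P:links}(iii) gives $q=\Av^*\mathsf C_a\Av v+o(1)$ in $L^p_{\rm loc}$. Moreover $|\mathsf C_a\Av v|\le\bar q\circ\iota$, where
\[
\bar q(y)=\sup_K\Big|\ep^{-N}\int K\big(\xi',(\iota\xi'-y)/\ep\big)\,\Av v(\xi')\Big|,\qquad\ep=a/r,
\]
and $K$ runs over a fixed compact set of Lipschitz kernels. The functions $\bar q$ are bounded in $L^p_{\rm loc}(\R^N)$.

\smallskip
\textit{Claim: $\bar q\to0$ in measure.}

Because the Gauss map is a submersion, pairs of nearby points on a common sheet have a density on $\R^N\times\R^N$. This density is $O(|y-y'|^{k-N})$ and converges off the diagonal. It therefore defines, locally on $L^2$, compact operators which converge in norm.

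Let $\phi_a(y)$ be bounded functions with bounded supports, Lipschitz at scale $\ep$, and weakly null. By the compactness just noted, their mollifications along the sheets at a fixed scale $\theta$ tend to $0$ in $L^2$. Mollifying $\Av v$ at that scale changes it by $O(\theta)$. Hence $\int\phi_a\,\Theta(\xi)\cdot\Av v\to0$ for every smooth $\Theta$.

Since $v$ is weakly null, the same holds when $\phi_a$ has any weak limit. Approximate $K$ by sums of products $\Theta(\xi')K_0(\cdot)$. Take for $\phi_a$ the convolution of $K_0$, at scale $\ep$, with the sign of the corresponding integral. This gives $\bar q\to0$ in $L^1_{\rm loc}$ and proves the claim.

\smallskip
Thus $\bar q^{\,p/2}$ is weakly null in $L^2_{\rm loc}$. Using the same compact operators,
\[
\operatorname*{mean}_{\rm branches}\Big(\int_{D_R}\bar q^{\,p/2}\Big)^2\lesssim\iint_{B_{CR}\times B_{CR}}\frac{\bar q(y)^{p/2}\,\bar q(y')^{p/2}}{|y-y'|^{N-k}}+o(1)\to0 .
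\]
Taking $q_3=\Av^*\mathsf C_a\Av v$, we see that $[q]_R\to0$ in $L^p$ mean. This finishes Step 1.

\medskip
\noindent\textbf{Step 2:} \emph{$[u]+\|u\|_p\lesssim a^{-N/p}\|\F\|_*$.}

Suppose $[u]+\|u\|_p=1$ and $a^{-N/p}\|\F\|_*\to0$. Note that $h^{\alpha-1}=a^{-N/p}$. Testing with $u$ and using \eqref{E:camp}, we find that $\int|\nabla u|^2+a^{-1}\bS u\cdot u$ is bounded.

Along a subsequence, $X_u\to X$ uniformly, and $u$ converges weakly to a field on $\I$ with square integrable gradient along the sheets. Over $M_0$ this field is $X^\perp$, so $X\in H^1(M_0)$ by Korn's inequality. On the collars it is the Jacobi extension of $X^\perp$.

Test with $Z^\perp$, where $Z$ is smooth and vanishes near $\partial M$. The spring term is $O(\rho/h)$ by \eqref{E:kill} and the Cauchy--Schwarz inequality. In the limit,
\[
Q_V(X,Z)+\int_{\iota^{-1}M_0}\Pi X^\perp\cdot Z^\perp\,d\m=0 .
\]
Taking $Z$ equal on $M_0$ to an element of $\K$ gives $\Pi X^\perp=0$. Non-degeneracy then gives $X=0$.

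Hence $u\to0$ in $L^p$ over $M_0$. The estimate of Step 1 at $r=h$ shows that the traces of $u$ on the interface tend to $0$ in $L^p$. The Dirichlet problems on the collars are uniformly solvable, so $\|u\|_p\to0$. This contradicts Step 1.

\medskip
\noindent\textbf{Step 3:} \emph{Conclusion.}

Step 2 and \eqref{E:camp} bound the last two terms of $\|u\|_{\mathcal S}$. Local elliptic estimates at scale $h$ for \eqref{E:v} bound $\|u\|_{W^{1,p}}$ over $M_0$. The Dirichlet problem then bounds it on the collars. For fixed $a$, the form $Q$ is a compact perturbation of the Neumann Laplacian on finitely many sheets. So uniqueness implies existence. \qed

\section{Proof of the main results}\label{S:proof}

In this section we solve the nonlinear problem and deduce Theorem \ref{T:main} and Corollary \ref{C:emb}.

\subsection{The glued immersion}

Let
\[
\mathcal U=\{u:\ \|u\|_{\mathcal S}\le a^{1/2+3\ga/4},\ \ \|u\|_{W^{2,p}}\le a^{-2k\ga}\}.
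\]
Passing from $L^p(\m_a)$ to a single sheet costs a factor $m^{1/p}$. Passing from $L^p$ to $L^\infty$ by the Gagliardo--Nirenberg inequality costs another factor $a^{-C/p}$, with $C$ independent of $p$. Fix $p$ so large that these losses, and the loss in Theorem \ref{T:linear}, are at most $a^{-\ga/20}$. For $u\in\mathcal U$ and $W=\hat u$ we then have
\begin{equation}\label{E:sup}
|W|+|\nabla W|\le a^{1/2+2\ga/3},\qquad|\nabla^2X_u|\le1,\qquad|w_u|\le a^{1+2\ga/3}\ \text{ over }M_0 .
\end{equation}

Replace each sheet by $\Exp W$. For a link at $x$, use normal coordinates at $\Exp_xX_u(x)$, with the transported frame, rescaled by $1/a$. Parametrize the sheet near $\xi_i$ by $T_i$, using its graph parametrization before the deformation. This defines a datum on $\{|y|\le4d/a\}$. By \eqref{E:scales} and \eqref{E:sup}, it has the form
\[
A+\big(a^{-1}\Av w_u(\xi_i)\big)_i+O(a^{1/7}),
\]
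where $A$ is the affine datum of the link and the middle term is a translation of the planes.

Cut off the last term outside $\{|y|\le3d/a\}$, and apply Lemma \ref{L:inner} with $R=d/a$ and $\mathfrak e=a^{1-3k\ga}$. Replace the $n$ discs $\{|y|\le R\}$ by the solution $f$, with each $V_i$ cut off by $\chi_R$. By Proposition \ref{P:links}(i), these modifications are disjoint. The result is a compact, properly immersed $W^{2,p}$ submanifold $\Si_u$.

Regard the $b_i$ of Lemma \ref{L:inner} as vector densities on the original sheets, in the original units. The transfer maps differ from the identity by $O(d+|W|)$, and they agree up to $O(d)$ on all ends of one link. Lemma \ref{L:inner} and \eqref{E:kill} give
\begin{gather}
a^{1-k}\int_\si b_i=F_i+a^{-1}\textstyle\sum_lS_{il}\Av u(\xi_l)+O(a^{4\ga/3}),\label{E:b1}\\
a^{1-k}\Big|\sum_i\int_\si b_i\Big|\lesssim sa^{-C\ga},\qquad\Big(d^{-k}\int_\si|b_i|^p\Big)^{1/p}\lesssim a^{-(k+1)\ga}.\label{E:b2}
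\end{gather}
In these formulas $\int_\si$ is integration against area, and $C$ depends only on $k$. We take $\ga$ so small that $sa^{-C\ga}\le a^{1/2+\ga}$ for each such $C$ that occurs below.

Let $b$ be the sum of all the $b_i$. The \emph{outer equation} is $\mathcal N(u)=0$, where
\[
\mathcal N(u)(\psi)=\frac1m\sum_\si\frac{d}{d\tau}\Big|_{\tau=0}\big|\Exp(W+\tau\hat\psi)\big|+\int b\cdot\hat\psi+\int_{\iota^{-1}M_0}\Pi u\cdot\psi .
\]
Testing with $\hat\psi$ instead of $\psi$ is what lets us use the first bound in \eqref{E:b2}.

\subsection{Solving the outer equation}

\begin{lemma}\label{L:error}
For $u\in\mathcal U$ we have $\|\mathcal N(u)-Q(u,\cdot)\|_*\lesssim a^{1/2+\ga}$.
\end{lemma}

\begin{proof}
Let $\|\psi\|_{\mathcal T}=1$. By Taylor's formula and \eqref{E:sup}, the area term is
\[
-\int H\cdot X_\psi-\int H\cdot w_\psi+\frac1m\sum_\si\delta^2\si(\hat u,\hat\psi)+O(a).
\]
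The first integral is negligible, because it vanishes for $\m$ and $X_\psi$ is smooth at scale $h$.

In $\int b\cdot X_\psi$, replace $X_\psi$ by its value at the center of each link. The error is at most $CdX_\psi^*$ pointwise. By \eqref{E:b2} and Proposition \ref{P:links}(i), the whole term is $O(sa^{-C\ga})$.

In $\int b\cdot w_\psi$, replace $w_\psi$ by $\Av w_\psi(\xi_i)$ on the support of $b_i$. By the Poincar\'e inequality on $\rho$-discs, the total error is $O(sa^{-C\ga})$. By \eqref{E:b1}, what remains is
\[
\int\mathbf F\cdot w_\psi+\frac1a\int\bS u\cdot w_\psi+O(a^{4\ga/3}h).
\]
Proposition \ref{P:links}(ii) gives $\int(\mathbf F-H)\cdot w_\psi=O(a^\ga h)$. Finally, \eqref{E:kill} and \eqref{E:sup} show that replacing $w_\psi$ by $\psi$ in the spring term costs $O(\rho)$.
\end{proof}

Define $\Psi(u)=u'$ by $Q(u',\cdot)=Q(u,\cdot)-\mathcal N(u)$. Theorem \ref{T:linear} and Lemma \ref{L:error} give $\|u'\|_{\mathcal S}\le a^{1/2+3\ga/4}$.

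Write the same equation as a Neumann problem for $-\Delta u'$. The terms $a^{-1}\bS u$ and $a^{-1}\bS u'$ are bounded in $L^p$, and $\psi\mapsto\hat\psi$ is bounded on $L^{p'}$. Hence
\[
\|u'\|_{W^{2,p}}\lesssim1+h\|W\|_{W^{2,p}}+\|b\|_p\lesssim a^{-(k+1)\ga}.
\]
So $\Psi$ maps $\mathcal U$ to itself.

The set $\mathcal U$ is convex and weakly compact in $W^{2,p}$, and weak convergence in it implies $C^1$ convergence. All the equations are quasilinear and the inner solution is unique, so $\Psi$ is weakly continuous. The Schauder--Tychonoff theorem gives $u\in\mathcal U$ with $\mathcal N(u)=0$.

\subsection{Proof of Theorem \ref{T:main}}

Let $\Si=\Si_u$.

\smallskip
\noindent\textbf{Step 1:} \emph{$\Si$ is a smooth free boundary minimal submanifold.}

The boundary term in $\mathcal N(u)=0$ says that $\Si$ meets $\partial M$ orthogonally.

Put $\bN=\E(\Exp W)+b$. On the annuli $R/2\le|y|\le R$ this is $\E$ of $\Si$, and elsewhere it is $\E$ of the deformed sheet. In both cases it is orthogonal to a plane close to the original tangent plane, so $|\bN^\top|\le o(1)|\bN|$.

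Write $\Pi u=K^\perp$ with $K\in\K$. The equation says that
\[
\int(\bN+1_{M_0}K^\perp)\cdot\psi=-\int\bN^\top\cdot X_\psi
\]
for all normal $\psi$. Hence $\|\bN+1_{M_0}K^\perp\|_p\le o(1)|K|$.

By \eqref{E:tang}, $\E$ of $\Si$ is $\sum\zeta_i\bN$ inside a junction, up to an error of relative size $(1+|y|)^{1-k+\ga}$. The junctions occupy $\m_a$-measure $O((d/s)^k)=o(1)$. Since $K$ generates isometries of $M$,
\[
0=\frac1m\,\delta\Si(K)=-\int_{\iota^{-1}M_0}|K^\perp|^2+o(1)|K|^2 .
\]
So $K=0$ and $\bN=0$, and \eqref{E:tang} shows that $\Si$ is minimal. It is of class $W^{2,p}$ with $p>k$. Writing it locally as a graph, elliptic regularity shows that it is smooth up to the boundary. Its boundary is non-empty, since the design contains collars.

\smallskip
\noindent\textbf{Step 2:} \emph{$\Si$ is connected.}

Suppose the sheets split into two classes with no link between them. Let $Z$ be smooth and vanish near $\partial M$. Let $v=Z^\perp$ on the first class and $v=0$ on the second. By \eqref{E:kill}, $\|Q(v,\cdot)\|_*\le C$. Theorem \ref{T:linear} then shows that $v=X_v^\perp+o(1)$ uniformly over $M_0$, and that $X_v$ varies by $o(1)$ on $h$-balls.

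In a given $h$-ball one class carries at least half of the measure, and its planes determine a vector from its normal parts. If this is the second class, then $X_v=o(1)$ there. So $Z^\perp=o(1)$ on every sheet of the first class in the ball. Letting $Z$ run through a finite spanning set, we see that there is no such sheet. The other case is symmetric.

Thus each $h$-ball of $M_0$ meets only one class. Since $M_0$ is connected, one class is empty.

\smallskip
\noindent\textbf{Step 3:} \emph{Equidistribution.}

As $a\to0$, the varifolds $m^{-1}\Si$ converge to the design. Proposition \ref{P:design} and a diagonal argument give the first limit in (iii).

For any smooth field $Z$ on $M$ we have $\int_{\partial\Si_j}Z\cdot\nu=\int_{\Si_j}\Div_{\Si_j}Z$. Therefore
\[
\frac1{|\Si_j|}\int_{\partial\Si_j}Z\cdot\nu\to\frac k{N|M|}\int_M\Div Z=\frac k{N|M|}\int_{\partial M}Z\cdot\nu .
\]
This gives the second limit. \qed

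\subsection{Proof of Corollary \ref{C:emb}}

We adapt the argument of \cite{White}. Take $\Si$ from Theorem \ref{T:main}. Identify points at which the image has the same germ. By unique continuation this is a covering, so we may assume that distinct points have distinct germs. The double points then form a closed nowhere dense set. Hence some interior ball $B$ meets $\Si$ in a single embedded disc.

Conformal changes supported in $B$ can add a non-negative potential on this disc to the Jacobi operator $L$ while keeping $\Si$ minimal. No non-zero Jacobi field vanishes on an open set. So a small change of this kind makes $\Si$ non-degenerate.

Conformal changes also produce, to first order, any mean curvature supported in the disc. The corresponding deformations of $\Si$ are the free boundary solutions of $Lv=f$ with $f$ supported in the disc. They take arbitrary normal values at any two distinct points outside the disc. Otherwise a non-zero combination of Green's functions with those poles would vanish on the disc, contrary to unique continuation.

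The set of pairs of distinct points with the same image is compact. So there is a finite-dimensional family of nearby metrics for which the two-point map of the deformed immersions is transverse to the diagonal. Here the diagonal is that of $M$ for interior pairs and that of $\partial M$ for boundary pairs. By properness there are no mixed pairs.

Since $2k<N$ and $2(k-1)<N-1$, Sard's theorem gives arbitrarily close metrics for which the solution is embedded. A non-degenerate proper embedding persists under small changes of the metric, which gives openness. \qed

\appendix
\section{Proof of Proposition \ref{P:junction}}\label{A}

In the directions orthogonal to $\R^{k+1}$ a Jacobi field is harmonic, and $\sum h_i\cdot\phi_i=\int|\nabla u|^2$. So we may work in $\R^{k+1}$.

We use the following standard facts about the catenoid, which follow from separation of variables (see \cite{FP}). Its bounded Jacobi fields are spanned by translations and the dilation. Translations have zero flux. Those orthogonal to the axis decay like $|y|^{1-k}$, and they are the only fields that decay on both ends. No non-zero bounded field decays faster than this on one end. The dilation has $h_i\cdot\phi_i>0$ on both ends.

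\medskip
\noindent\textbf{Step 1:} \emph{Construction.}

Let $\mathcal C$ be the catenoid with axis $e_{k+1}$ and unit waist. At each of the $2k$ points $p_j=\pm e_l$, $l\le k$, place outside $\mathcal C$ a catenoid of waist radius $\tau$ and axis $\R p_j$. Choose it so that its inner end is asymptotic to the tangent plane of $\mathcal C$ at $p_j$.

Interpolate between this end and $\mathcal C$ on the annulus of radii $r$ and $2r$, where $r=\tau^{1-1/k}$. Both graphs are $O(r^2)$ there, so the mean curvature is bounded and supported in the annuli. The hypersurface is invariant under all coordinate reflections, and its ends are as required.

Let $\varrho$ be $\tau$ plus the intrinsic distance to the nearest small waist, and put $\beta=(k-2)/2$. Use scale-invariant H\"older norms with weight $\varrho^{-\beta}$ for $u$ and $\varrho^{-\beta-2}$ for $Lu$. We claim that $L$ is uniformly invertible on invariant fields as $\tau\to0$.

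Otherwise, rescale at a point where $\varrho^\beta|u|$ is nearly maximal. We obtain a non-zero limit of one of three kinds:
\begin{itemize}
\item a harmonic function on $\R^k\setminus\{0\}$ bounded by $|y|^{-\beta}$;
\item a decaying invariant Jacobi field on $\mathcal C$, with removable singularities at the $p_j$;
\item a decaying Jacobi field on a small catenoid, invariant under the reflections which fix its axis.
\end{itemize}
None of these exists, which proves the claim.

The mean curvature has norm $O(r^{\beta+2})=o(\tau^{\beta+1})$. So the contraction principle gives an invariant minimal hypersurface $G_\tau$ with the same asymptotic planes.

On the ends of $\mathcal C$, and on the rescaled outer ends of the small catenoids, the slope of $G_\tau$ is $O(|y|^{-\beta-1})$ uniformly in $\tau$. Hence on each end a bounded Jacobi field is controlled by its flux and its size on a fixed compact piece. Also, limits and fluxes pass to bounded, locally uniform limits.

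Let $\Omega_\tau$ be the compact part of $G_\tau$ obtained by cutting the ends off at a large fixed radius, in these units.

\medskip
\noindent\textbf{Step 2:} \emph{For small $\tau$, a bounded Jacobi field with zero fluxes is a translation.}

Suppose not. Subtract a translation to make $u$ orthogonal to all translations on a fixed piece of $\mathcal C$ away from the $p_j$. Normalize $\sup_{\Omega_\tau}\varrho^{k-1/2}|u|=1$.

In the region between the scales $\tau$ and $1$, a limit is a harmonic function bounded by $|y|^{1/2-k}$, hence zero. On a small catenoid, a limit is bounded and is $O(|y|^{1/2-k})$ on the inner end, hence zero.

So there is a non-zero limit $u_0$ on $\mathcal C\setminus\{p_j\}$. By its growth, $Lu_0$ is a distribution of order at most one at each $p_j$. The Wronskian of $u$ with any translation vanishes around each small neck, because both fields have zero flux on the end beyond it. So $Lu_0$ annihilates the translations at each $p_j$.

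The Gauss map of $\mathcal C$ is a local diffeomorphism, so the translations realize all $1$-jets at $p_j$. Thus $u_0$ is smooth and has zero fluxes, and it is a translation. The normalization gives $u_0=0$, a contradiction.

\medskip
\noindent\textbf{Step 3:} \emph{Positivity.}

The form $\sum h_i\cdot\phi_i$ is symmetric and invariant under the reflections. So we may assume that $u$ is even or odd under each of them.

Suppose $u$ is odd under the reflection of $e_l$. Then the flux vanishes on the ends which are not normal to $e_l$, and the two remaining fluxes are equal. The Wronskian with the translations gives $\sum\phi_i=0$. So all fluxes vanish, and Step 2 applies.

Suppose $u\ne0$ is even under all reflections, and $\sum h_i\cdot\phi_i\le0$ along a sequence $\tau\to0$. Normalize so that the largest of the following equals $1$: the quantity $\sup_{\Omega_\tau}\varrho^\beta|u|$, the fluxes on the ends of $\mathcal C$, and $\tau^{-\beta}$ times the other fluxes.

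On $\mathcal C$, the field $u$ converges to a multiple of the dilation. On each rescaled small catenoid, $\tau^\beta u$ converges to a bounded invariant field which vanishes at infinity on the inner end. This is a multiple of the dilation about a point of the inner asymptotic plane. It has $h\cdot\phi>0$ on the outer end unless it is zero. Since $2\beta=k-2$, the rescaling preserves $h\cdot\phi$.

Limits between the two scales vanish, so one of the limits above is non-zero. Hence $\sum h_i\cdot\phi_i$ has a positive limit, a contradiction. Take $G=G_\tau$ with $\tau$ small. \qed

\end{document}
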